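\documentclass[leqno,12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[subsection]
\newtheorem{corollary}[lem]{Corollary}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{fact}[lem]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{exa}[lem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Hh}{\mathbb H}
\newcommand{\f}{\mathfrak}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Aff}{\operatorname{Aff}}
\newcommand{\odd}{\mathrm{odd}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\w}{\dot w}

\begin{document}

\title{The Auslander Conjecture\\ outside a Short List of Representations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

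\noindent
\textit{Mathematics Subject Classifications\/} (2020):
Primary: 57S30; Secondary: 20H15, 22E40, 22E46, 53C30.

\medskip
\noindent
\textit{Key words\/}: discontinuous group, affine transformation,
crystallographic group, Auslander conjecture, Zariski dense subgroup.

\begin{abstract}
The Auslander conjecture predicts that a group $\Gamma$ of affine
transformations acting properly discontinuously and cocompactly on $\R^n$ is
virtually polycyclic. We prove it in every dimension, unless a simple factor of
the Zariski closure of $\Gamma$ acts on $\R^n$ with an irreducible constituent
from an explicit short list. Nothing is assumed about the radical or about an
invariant volume. For instance, the conjecture holds whenever each non-compact
simple factor is of Hermitian type or of real rank one. The proof rests on a
structure theorem for all properly discontinuous affine groups: modulo a
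solvable normal subgroup, such a group embeds discretely in the product of its
compact and `odd' simple factors.
\end{abstract}

\section{Crystallographic groups and their linear parts}

This article studies how proper discontinuity of an affine action constrains the
position of the acting group in its Zariski closure.

\subsection{Discontinuous groups --- the affine case}

For a homogeneous space of a reductive Lie group, proper discontinuity can be
read off from the Cartan projection \cite{benoist,kobayashi96}. No criterion of
comparable strength is known for the affine group $\Aff(\R^n)$. Kobayashi and
Nasrin \cite{kn} determined the properly discontinuous actions of $\mathbb Z^k$
on $\R^{k+1}$ inside a nilpotent subgroup, and pointed to the following problem
as a measure of our ignorance in general. A subgroup of $\Aff(\R^n)$ is
\textit{crystallographic} if it acts properly discontinuously with compact
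quotient.

\begin{itemize}
\item[\bfseries(A):] (\textit{Auslander conjecture} \cite{auslander})
Every crystallographic subgroup $\Gamma$ of $\Aff(\R^n)$ is virtually polycyclic.
\end{itemize}

Compactness is essential. In answer to a question of Milnor \cite{milnor},
Margulis \cite{margulis} found free groups of rank two acting properly
discontinuously on $\R^3$. By now there are such examples with many different
linear parts \cite{ams02,smilga22}, and every right-angled Coxeter group acts
properly discontinuously on some $\R^n$ \cite{dgk}.

Statement (A) was proved for $n=3$ by Fried and Goldman \cite{fg}, for $n\le5$
by Tomanov \cite{tomanov16}, and for $n\le6$ by Abels, Margulis and Soifer
\cite{ams6}. In arbitrary dimension it is known for groups preserving a
Lorentzian metric \cite{gk}, for linear parts contained in a group of real rank
one \cite{grm}, more generally when all simple factors of the Zariski closure
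have real rank at most one \cite{soifer,tomanov90,tomanov16}, and for groups
preserving a metric of signature $(n-2,2)$ \cite{ams05}. Other results exclude
even non-cocompact actions when the Zariski closure of the linear part is a
semisimple group in a suitable representation \cite{ams02,ams11,smilga20}.

Two difficulties appear beyond these cases. First, the Zariski closure of the
linear part may have a large unipotent radical, which couples the composition
factors of $\R^n$. Second, it may have several simple factors, some of which do
admit proper affine actions of free groups, and $\Gamma$ may project densely to
each of them.

\subsection{Summary of this article}\label{SS:summary}

Let $\f s$ be a maximal semisimple subalgebra of the Lie algebra of the Zariski
closure of $\Gamma$. Through the linear part, $\R^n$ is an $\f s$-module. We call
the following irreducible real modules of simple real Lie algebras, and their
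duals, \textit{residual}:
\begin{equation}\label{E:list}
\begin{array}{lll}
\f{sl}_m(\R) & \text{on }\R^m & (m\ge3\text{ odd}),\\
\f{sl}_m(\R) & \text{on }\Lambda^2\R^m & (m\ge4),\\
\f{so}(p,q) & \text{on }\R^{p+q} & (p\ge q\ge3,\ q\text{ odd}),\\
\f{so}_{4k+3}(\C) & \text{on }\C^{4k+3} & (k\ge1),\\
\f g_{2(2)},\ \f g_2(\C),\ \f e_{6(6)} & \text{on }\R^7,\ \C^7,\ \R^{27} & \text{respectively}.
\end{array}
\end{equation}
We prove that \textit{{\upshape(A)} holds for $\Gamma$ unless $\R^n$ contains a
residual module of some simple ideal of $\f s$} (Theorem~\ref{T:auslander}).
This contains the results on (A) in arbitrary dimension in
\cite{gk,grm,soifer,tomanov90,ams05}, and allows any number of simple factors of
any rank. It holds equally for Tomanov's generalization of (A) to homogeneous
spaces \cite{tomanov16}. The full conjecture is not settled here: our method
leaves the modules \eqref{E:list} open, and so it does not replace the
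low-dimensional results quoted above.

The other main result, Theorem~\ref{T:discrete}, needs no compactness. We
divide the non-compact simple ideals of $\f s$ into `even' and `odd' ones
according to the action of the longest Weyl group element, and show that the
even ones can be forgotten without destroying discreteness. Hence the
cohomological dimension of $\Gamma$, modulo a solvable normal subgroup, is at
most the dimension of the Riemannian symmetric space of the odd factors. Outside
the list \eqref{E:list}, this is too small for a cocompact action.

To prove Theorem~\ref{T:discrete}, we suppose that it fails and construct
$w_0,t\in\Gamma$ such that the elements
\[
w_{j+1}=w_j\,t\,w_j^{-1}
\]
tend to infinity in the even factors, while all of them move a fixed compact set
to a set that meets it. This recursion is familiar from the discreteness
criteria of Shimizu and J{\o}rgensen \cite{shimizu,jorgensen}. The conditions
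needed to run it are open, so a rescaling in the manner of Zassenhaus and
Auslander (see \cite[Ch.~VIII]{rag}) disposes of the unipotent radical.

Several other ideas come from earlier work. Playing an element against its
inverse goes back to \cite{margulis,ams02}; the role of the longest Weyl group
element and of its $(-1)$-eigenspace was brought out by Benoist \cite{benoist}
and Smilga \cite{smilga20,smilga22}; and the comparison of cohomological
dimensions is used in \cite{gk,grm,tomanov90}.

\section{Statement of the results}

This section fixes the setting and states Theorems~\ref{T:discrete} and
\ref{T:auslander}.

\subsection{Homogeneous spaces of affine type}\label{SS:setting}

Let $G$ be the group of real points of a Zariski connected linear algebraic group
over $\R$. We write $G=L\ltimes U$, where $U$ is the unipotent radical and $L$ is
reductive, and denote the projection by $\ell:G\to L$. Let $H$ be an algebraic
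subgroup containing $L$. We set
\[
X:=G/H\simeq U/(U\cap H),\qquad o:=eH,\qquad V:=T_oX,\qquad
\f s:=[\f l,\f l].
\]
As a variety, $X$ is isomorphic to an affine space, and $V$ is an $L$-module. Our
standing assumption is:
\begin{equation}\label{E:setting}
\text{$\Gamma\subset G$ is Zariski dense and acts properly discontinuously on $X$.}
\end{equation}

\begin{exa}\label{X:affine}
Let $\Gamma\subset\Aff(\R^n)$ act properly discontinuously. After passing to a
subgroup of finite index, its Zariski closure $G$ is Zariski connected. The
reductive group $L$ fixes a point $o\in\R^n$. The orbit $X=G\cdot o=U\cdot o$ is
closed, because $U$ is unipotent. Thus \eqref{E:setting} holds, and $V$ is an
$\f s$-submodule of $\R^n$. If $\Gamma\backslash\R^n$ is compact, so is
$\Gamma\backslash X$.
\end{exa}

A superscript ${}^\circ$ will denote the identity component in the ordinary
topology.

\subsection{Even representations}\label{SS:even}

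Consider a connected linear semisimple Lie group without compact factors, with
Iwasawa decomposition $KAN^+$. Let $N^-$ be opposite to $N^+$, and $M$ the
centralizer of $\f a$ in $K$. Let $\omega$ be the longest element of the
restricted Weyl group, and $\w\in K$ a representative. We put
\[
\f a_0:=\{Y\in\f a:\omega Y=-Y\},\qquad
\f a_1:=\{Y\in\f a:\omega Y=Y\},\qquad A_i:=\exp\f a_i .
\]
We recall that
\begin{equation}\label{E:MF}
M=M^\circ F,
\end{equation}
where $F=K\cap\exp(\sqrt{-1}\,\f a)$ is a finite central subgroup of $M$
\cite[Theorem~7.53]{knapp}.

\begin{defn}
A finite-dimensional real representation $V$ is \textit{even} if every connected
component of $M\w$ contains an element acting as the identity on
\[
V^0:=\{v\in V:\f a_0v=0\}.
\]
Otherwise it is \textit{odd}.
\end{defn}

The condition is unchanged under finite coverings, so it depends only on the
representation of the Lie algebra. For example, $\R^2$ is even for
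$\f{sl}_2(\R)$, whereas the adjoint representation, which underlies Margulis'
examples, is odd.

\subsection{Discreteness in the odd factors}

We return to Section~\ref{SS:setting}. Let $\f s_\ev$ be the sum of the
non-compact simple ideals of $\f s$ for which $V$ is even, and $\f s_\odd$ the
sum of all the other simple ideals, the compact ones included. The adjoint group
of $L$ splits accordingly, and we obtain a homomorphism with solvable kernel
\[
\pi=(\pi_\odd,\pi_\ev):G\longrightarrow S_\odd\times S_\ev .
\]

\begin{thm}[Discreteness]\label{T:discrete}
Under the assumption \eqref{E:setting}, the group $\pi_\odd(\Gamma)$ is discrete
in $S_\odd$, and $\Gamma\cap\Ker\pi_\odd=\Gamma\cap\Ker\pi$.
\end{thm}

The proof occupies Sections~\ref{S:holonomy} and \ref{S:proof}. For a semisimple
Lie algebra $\f r$, let $d(\f r)$ be the dimension of its Riemannian symmetric
space of non-compact type. A torsion-free discrete subgroup of $S_\odd$ acts
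freely and properly on a contractible manifold of dimension $d(\f s_\odd)$.
Hence:

\begin{corollary}\label{C:cd}
If $\Gamma$ is torsion-free and $\Gamma\cap\Ker\pi$ is trivial, then the
cohomological dimension of $\Gamma$ is at most $d(\f s_\odd)$.
\end{corollary}

\subsection{Cocompact actions}

\begin{thm}[Auslander conjecture outside the residual modules]\label{T:auslander}
Assume \eqref{E:setting}, and let $\Gamma\backslash X$ be compact. If $V$ contains
no residual module \eqref{E:list} of a simple ideal of $\f s$, then $\Gamma$ is
virtually polycyclic.

In particular, a crystallographic subgroup of $\Aff(\R^n)$ is virtually
polycyclic if $\R^n$ contains no residual module of a simple ideal of $\f s$.
\end{thm}

The first statement is proved in Section~\ref{S:auslander}, and the second
follows from it by Example~\ref{X:affine}. Looking only at the Lie algebras in
\eqref{E:list}, we get:

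\begin{corollary}\label{C:types}
Statement {\upshape(A)} holds for $\Gamma$ if no simple ideal of $\f s$ is
isomorphic to $\f{sl}_m(\R)$ $(m\ge3)$, $\f{so}(p,q)$ $(p\ge q\ge3$, $q$ odd$)$,
$\f{so}_{4k+3}(\C)$ $(k\ge1)$, $\f g_{2(2)}$, $\f g_2(\C)$ or $\f e_{6(6)}$.
For instance, it holds if every simple ideal of $\f s$ is compact, or of real
rank one, or of Hermitian type, or isomorphic to one of $\f{sl}_m(\C)$,
$\f{sl}_m(\Hh)$, $\f{sp}_m(\C)$, $\f{sp}(p,q)$.
\end{corollary}

\section{Bruhat components of Zariski dense subgroups}\label{S:holonomy}

This section concerns semisimple groups only. Its aim is
Proposition~\ref{P:component}, which will supply the element $t$ of
Section~\ref{SS:summary}.

\subsection{Setting and two lemmas}\label{SS:two}

Let $L_*=L_1L_2$ be a connected linear semisimple Lie group, the almost direct
product of connected normal subgroups $L_1$ and $L_2$. We assume that $L_2$ is
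non-trivial and has no compact factor; $L_1$ may be trivial. Let
$p:L_*\to Q:=L_*/L_2$ be the projection. Throughout the section,
\begin{equation}\label{E:Lambda}
\text{$\Lambda\subset L_*$ is a Zariski dense subgroup, and $p(\Lambda)$ is dense in $Q$.}
\end{equation}
The notation of Section~\ref{SS:even} refers to $L_2$.

\begin{lem}\label{L:dense}
For every non-empty Zariski open subset $\mathcal O$ of $L_*$, the set
$p(\Lambda\cap\mathcal O)$ is dense in $Q$.
\end{lem}

\begin{proof}
For a symmetric neighbourhood $O$ of the identity in $Q$, put
$\Lambda_O=\Lambda\cap p^{-1}(O)$. By the descending chain condition, the Zariski
closure $J$ of $\Lambda_O$ is the same for all sufficiently small $O$. Since
$\Lambda_O\Lambda_O\subset\Lambda_{O^2}$, it is a group. As $Q$ is connected and
$p(\Lambda)$ is dense, $\Lambda_O$ generates $\Lambda$, so $J=L_*$. Hence every
translate $\lambda\Lambda_O$ $(\lambda\in\Lambda)$ meets $\mathcal O$.
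\end{proof}

\begin{lem}\label{L:group}
Let $\Sigma\subset L_*$ be a closed subsemigroup such that $p|_\Sigma$ is proper
and has dense image. Then $\Sigma$ is a Lie subgroup with finitely many connected
components, and its Lie algebra is algebraic.
\end{lem}

\begin{proof}
The image is closed, so $p(\Sigma)=Q$. The set $\Sigma\cap\Ker p$ is a non-empty
compact subsemigroup of a group, hence a compact group. For $\sigma\in\Sigma$
there is $\sigma'\in\Sigma$ with $\sigma\sigma'\in\Sigma\cap\Ker p$, and therefore
$\sigma^{-1}\in\Sigma$. Thus $\Sigma$ is an extension of the connected semisimple
group $Q$ by a compact group. It has finitely many components, and $\Sigma^\circ$
is the product of a compact torus and a connected semisimple subgroup. Both of
these have algebraic Lie algebras.
\end{proof}

\subsection{Sequences with generic Cartan projection}

We need elements of $\Lambda$ that stay bounded in $Q$ and go to infinity in a
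generic direction of $L_2$. The argument below is in the spirit of Gol'dsheid and
Margulis \cite{gom}. A linear form on $\f a$ is \textit{rational} if it is a
rational combination of roots.

\begin{prop}\label{P:generic}
Let $\Psi$ be a finite set of non-zero rational linear forms on $\f a$. There is
a sequence in $\Lambda$ of the form
\begin{equation}\label{E:gk}
g_k=\kappa_k\exp(H_k)\,\kappa_k',\qquad
\kappa_k\to\kappa,\quad\kappa'_k\to\kappa'\ \text{ in }L_*,\quad H_k\in\f a,
\end{equation}
such that $\alpha(H_k)\to+\infty$ for every positive root $\alpha$, and
$\psi(H_k)$ tends to $+\infty$ or to $-\infty$ for every $\psi\in\Psi$.
\end{prop}

\begin{proof}
Enlarge $\Psi$ so that it contains the roots and is stable under the Weyl group.
Consider the sequences \eqref{E:gk} for which every $\psi(H_k)$ has a limit in
$[-\infty,+\infty]$, for example a constant one. Choose one for which the set
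$\Psi_0$ of forms with finite limit has the least cardinality. It suffices to
prove $\Psi_0=\emptyset$, since a Weyl group element then moves $H_k$ into the
positive chamber.

Let $\f b\subset\f a$ be the common kernel of $\Psi_0$, and $B=\exp\f b$. The
sequence $H_k$ converges modulo $\f b$, so after changing $\kappa_k$ we may assume
$H_k\in\f b$. Let $Z_{\f b}$ be the centralizer of $\f b$ in $L_*$, and
$N_{\f b}^\pm$ the unipotent subgroups belonging to the roots with
$\alpha(H_k)\to\pm\infty$. Write $Z_{\f b}=B\times D$ with $D$ a closed subgroup.
The set $N_{\f b}^-Z_{\f b}N_{\f b}^+$ is Zariski open in $L_*$. When it contains
$\kappa't\kappa$ for some $t\in\Lambda$, let $h(t)\in Z_{\f b}$ be the middle
component of that element. Let $\Sigma\subset D$ be the closed semigroup
generated by the $D$-components of all the $h(t)$. By Lemma~\ref{L:dense},
$p(\Sigma)$ is dense in $Q$.

Conjugation by $\exp(H_k)$ contracts $N^-_{\f b}$, and conjugation by
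$\exp(-H_k)$ contracts $N^+_{\f b}$. Induction on $j$ therefore gives, for fixed
$t_1,\dots,t_j$ as above,
\begin{equation}\label{E:product}
g_kt_1g_k\cdots t_jg_k
=\mu_k\exp\bigl((j+1)H_k\bigr)\,h(t_1)\cdots h(t_j)\,\mu_k',
\end{equation}
with $\mu_k\to\kappa$ and $\mu'_k\to\kappa'$ as $k\to\infty$.

We claim that $p|_\Sigma$ is proper. If not, there are products $\sigma_i$ of
elements $h(t)$ that tend to infinity modulo $B$, while $p(\sigma_i)$ stays
bounded. By the Cartan decomposition of $Z_{\f b}\cap L_2$, we have
$\sigma_i=x_i\exp(Y_i)x_i'$ with $x_i,x_i'$ bounded in $Z_{\f b}$ and
$Y_i\in\f a$ unbounded modulo $\f b$. Along a subsequence,
$|\psi_0(Y_i)|\to\infty$ for some $\psi_0\in\Psi_0$. Apply \eqref{E:product} to
$\sigma_i$, with $k=k(i)$ so large that $\mu_k,\mu'_k$ are within $1/i$ of their
limits and
\[
|\psi(H_k)|\ge i+|\psi(Y_i)|\qquad(\psi\in\Psi\setminus\Psi_0).
\]
Since $x_i$ commutes with $\exp(H_k)$, a subsequence of the resulting elements is
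again of the form \eqref{E:gk}. For it, $\psi_0$ and all the forms outside
$\Psi_0$ diverge. This contradicts minimality, and the claim follows.

Now Lemma~\ref{L:group} applies to $\Sigma$. As $\Psi_0$ is rational, $\f b$ is
algebraic too, so $B\Sigma$ has the same dimension as its Zariski closure. The
elements $h(t)$ are Zariski dense in $Z_{\f b}$, because the middle component is
a surjective regular map. Hence $\Sigma\supset D^\circ$. Thus $p$ is proper on
the vector group $A\cap D\simeq A/B$, which it maps to the identity. We conclude
that $\f b=\f a$, that is, $\Psi_0=\emptyset$.
\end{proof}

\subsection{Density of Bruhat components}\label{SS:bruhat}

Let $Z=L_1MA$ be the centralizer of $\f a$ in $L_*$. The union
$\widetilde Z=Z\cup Z\w$ is a group in which $A_0$ is normal, and we identify
\[
\widetilde Z/A_0\simeq L_1(M\cup M\w)\times A_1\subset L_* .
\]
The sets $N^\pm Z\w N^\pm$ are Zariski open in $L_*$, and their elements
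decompose uniquely into three factors. For $t\in N^+Z\w N^+$ we denote the middle
factor by $c(t)\in Z\w$.

Fix a sequence $g_k$ as in Proposition~\ref{P:generic}. Replacing $\Lambda$ by
$\kappa^{-1}\Lambda\kappa$, \textit{we assume that $\kappa=1$}. Put
\[
H_k^0:=H_k-\omega H_k\in\f a_0 .
\]
Every positive root tends to $+\infty$ on $H^0_k$. If $s\in\Lambda$ satisfies
$\kappa's\kappa'^{-1}\in N^-Z\w N^-$, let $e(s)\in Z\w$ be the middle factor of
the latter element. Since conjugation by $\exp(H_k)$ contracts $N^-$, we have
\begin{equation}\label{E:turn}
g_k\,s\,g_k^{-1}=a_k\,\exp(H_k^0)\,e(s)\,a_k',\qquad a_k,\,a'_k\to1\ \text{ in }L_* .
\end{equation}

We shall use the following result. An element of $L_2$ is \textit{loxodromic} if
it is conjugate to some $ma\in MA$ with $\log a$ in a fixed open Weyl chamber.
The class of $ma$ in $MA/[M,M]$ is then well defined.

\begin{fact}[Guivarc'h--Raugi {\cite[\S6]{gur}}]\label{F:GR}
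For a Zariski dense subgroup of $L_2$, the closed subgroup of $MA/[M,M]$ generated
by the classes of its loxodromic elements contains the identity component.
\end{fact}

\begin{prop}\label{P:component}
The closure $\mathcal P$ of $\{c(t):t\in\Lambda\cap N^+Z\w N^+\}$ in $Z\w/A_0$
contains a connected component of $Z\w/A_0$.
\end{prop}

\begin{proof}
Let $\mathcal E\subset Z\w/A_0$ be the set of classes of the elements $e(s)$.
Both $\mathcal P$ and $\mathcal E$ are stable under inversion, and both have dense
image in $Q$ by Lemma~\ref{L:dense}.

\smallskip\noindent
\textbf{Step 1.} We show $\mathcal P\mathcal E\mathcal P\subset\mathcal P$.
Let $t_i=n_ic_in_i'\in\Lambda\cap N^+Z\w N^+$ $(i=1,2)$, and write
$z_k=\exp(H_k^0)e(s)$ in \eqref{E:turn}. For large $k$ we can decompose
\[
n_1'a_k=\bar x_k\zeta_kx_k\in N^-ZN^+,\qquad \zeta_k\to1,\quad x_k\to n_1'.
\]
Then $z_k^{-1}x_kz_k\to1$, so we can also decompose
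\[
(z_k^{-1}x_kz_k)\,a_k'n_2=y_k\zeta'_k\bar y_k\in N^+ZN^-,\qquad\zeta'_k\to1 .
\]
This gives
\[
t_1\,(g_ksg_k^{-1})\,t_2
=n_1c_1\,\bar x_k\zeta_k\,z_k\,y_k\zeta'_k\bar y_k\,c_2n_2'
\ \in\ N^+\,(c_1\zeta_kz_k\zeta_k'c_2)\,N^+,
\]
because conjugation by an element of $Z\w$ interchanges $N^+$ and $N^-$. Modulo
$A_0$, the middle factor tends to $c_1e(s)c_2$. This proves the inclusion.

\smallskip\noindent
\textbf{Step 2.} By Step 1, the closure $\Sigma$ of $\mathcal P\mathcal E$ in
$Z/A_0=L_1M\times A_1$ is a semigroup, and $\Sigma\mathcal P\subset\mathcal P$. We
show that $\Sigma$ is a group containing $L_1[M,M]$.

Put $\Sigma^1=\Sigma\cap L_1M$. For $c\in\mathcal P$ and $e\in\mathcal E$ we have
\begin{equation}\label{E:comm}
(ce)(c^{-1}e^{-1})\in\Sigma^1 .
\end{equation}
The map $p$ is proper on $L_1M$. Hence $p(\Sigma^1)$ is a closed semigroup
containing all commutators of $Q$, and so it equals $Q$. By Lemma~\ref{L:group},
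$\Sigma^1$ is a group. Then \eqref{E:comm} gives $(ce)^{-1}\in\Sigma$, so that
$\Sigma$ is a group as well.

The elements $c(t)$ are Zariski dense in $Z\w$, so $A_0\Sigma$ is Zariski dense in
$Z$. Its commutators lie in $\Sigma^1$. The Zariski closure of $\Sigma^1$
therefore contains $[Z,Z]=L_1[M,M]$, which is connected by \eqref{E:MF}. By
Lemma~\ref{L:group} again, $\Sigma^1\supset L_1[M,M]$.

\smallskip\noindent
\textbf{Step 3.} We show that $\Sigma$ is open in $Z/A_0$. The group
$\Lambda_2=L_2\cap L_1\Lambda$ is Zariski dense in $L_2$. Take a loxodromic
element $h(ma)h^{-1}$ of $\Lambda_2$, with $h\in L_2$ and $\log a$ in the negative
chamber. Choose $\lambda_1\in L_1$ such that $\lambda=hyh^{-1}\in\Lambda$, where
$y=\lambda_1ma$. Choose $s,s'\in\Lambda$ with
\[
sh=n\zeta\bar n\in N^+ZN^-,\qquad h^{-1}s'=n_2c_2n_2'\in N^+Z\w N^+ .
\]
As $y^{-j}\bar ny^j\to1$, for large $j$ the element $(y^{-j}\bar ny^j)n_2$ lies in
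$N^+\zeta_jN^-$ with $\zeta_j\in MA$ and $\zeta_j\to1$. Consequently
\[
c(s\lambda^js')=\zeta\,y^j\zeta_j\,c_2 .
\]
Since $\Sigma$ is a group, it contains $\mathcal P\mathcal P^{-1}$, and hence the
classes of
\[
c(s\lambda^{j+1}s')\,c(s\lambda^js')^{-1}
=\zeta\,y\,\bigl(y^j\zeta_{j+1}\zeta_j^{-1}y^{-j}\bigr)\,\zeta^{-1}.
\]
On $MA$, conjugation by $y$ is conjugation by an element of the compact group
$M$. So these elements tend to $\zeta y\zeta^{-1}$. By Step 2, $\Sigma$ contains
the class of $ma$. Fact~\ref{F:GR} now shows that $\Sigma$ contains the identity
component of $Z/A_0$. Since $\Sigma\mathcal P\subset\mathcal P$, the proposition
follows.
\end{proof}

\section{Proof of Theorem~\ref{T:discrete}}\label{S:proof}

We go back to the setting of Section~\ref{SS:setting}. The main work is to prove
the following obstruction to proper discontinuity; Theorem~\ref{T:discrete} is
deduced from it in Section~\ref{SS:end}.

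\subsection{An obstruction to proper discontinuity}

\begin{prop}\label{P:core}
Let $L_1,L_2$ be connected Lie subgroups of $L$ whose Lie algebras are ideals of
$\f s_\odd$ and of $\f s_\ev$, respectively, with $L_2\ne\{1\}$. Let
$\Delta\subset G$ be a subgroup such that $\Lambda=\ell(\Delta)$ lies in $L_1L_2$
and satisfies \eqref{E:Lambda}. Then $\Delta$ does not act properly
discontinuously on $X$.
\end{prop}

Until the end of Section~\ref{SS:iteration} we keep these hypotheses and the
notation of Section~\ref{S:holonomy}.

\subsection{Rescaling, and the fixed subspace of $A_0$}\label{SS:rescale}

Let $E$ be a finite-dimensional algebraic representation of a semidirect product
of a reductive group and a normal unipotent group. There is a decomposition
$E=E_1\oplus\dots\oplus E_r$ for which the reductive factor is block diagonal and
the unipotent factor is block upper triangular, with identity diagonal blocks.
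Conjugation by $\bigoplus_i\rho^{\,i}\,\mathrm{id}_{E_i}$, with $\rho>0$ large,
will be called \textit{rescaling}. It fixes the reductive factor pointwise, and
brings all elements of a given compact set as close to their reductive parts as
we wish. We fix Euclidean norms on the representation spaces, and $\|\cdot\|$
denotes the operator norm.

We apply this to two representations. The first is a faithful one,
$G\subset GL(E)$. Then $\ell(g)$ is the block diagonal part of $g$. In
Proposition~\ref{P:generic} we take for $\Psi$ the set of non-zero forms
$\psi-\psi\circ\omega$, where $\psi$ runs over the weights of $\f a$ in $\End(E)$.
Conjugating $\Delta$ in $G$, we arrange that $\kappa=1$. Each weight $\psi$ either
vanishes on $\f a_0$ or satisfies $\psi(H_k^0)\to\pm\infty$. Accordingly
\[
\End(E)=\hat{\f n}^-\oplus\hat{\f z}\oplus\hat{\f n}^+ .
\]
For large $k$ this is the decomposition by the sign of the eigenvalues of
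$\operatorname{ad}H^0_k$. Put $\widehat N^\pm=1+\hat{\f n}^\pm$, and let
$\widehat Z$ be the centralizer of $\f a_0$ in $GL(E)$. Elements of $\widehat Z\w$
interchange $\hat{\f n}^+$ and $\hat{\f n}^-$. Hence
\[
\widehat{\mathcal C}:=\widehat N^+\,\widehat Z\w\,\widehat N^+
\]
is open in $GL(E)$, and the three factors of an element of $\widehat{\mathcal C}$
are unique and depend continuously on it. We still write $c(\cdot)$ for the middle
factor.

Let $Z_L$ be the centralizer of $\f a_0$ in $L$, and put
$U^\pm=U\cap\widehat N^\pm$, $U^0=U\cap\widehat Z$. Then $U=U^+U^0U^-$. The set
$\mathcal C_L=N^+Z_L\w N^+$ is open in $L$. We set
\[
\widetilde Z_G:=(Z_L\cup Z_L\w)\ltimes U^0 .
\]

\begin{lem}\label{L:cell}
If $x\in G$ and $\ell(x)\in\mathcal C_L$, then $x\in\widehat{\mathcal C}$, its
three factors lie in $G$, and we have $c(x)\in\widetilde Z_G$ and
$\ell(c(x))=c(\ell(x))$.
\end{lem}

\begin{proof}
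Write $\ell(x)=ncn'$, so that $x=n\,u^+u^0u^-\,cn'$ with $u^+u^0u^-\in U^+U^0U^-$.
Then $x=(nu^+)(u^0c)(c^{-1}u^-c\,n')$ is the required decomposition.
\end{proof}

The second representation records the action of $\widetilde Z_G$ on the closed
subvariety $X^0:=U^0\cdot o$ of $X$.

\begin{lem}\label{L:tau}
There is a finite-dimensional algebraic representation $\tau$ of $\widetilde Z_G$
with the following properties.
\begin{enumerate}
\item[\upshape1)] If $\|\tau(z_j)^{-1}\|$ is bounded for a sequence $z_j$, then
the points $z_j\cdot o$ stay in a compact subset of $X$.
\item[\upshape2)] $\tau$ is trivial on $A_0$.
\item[\upshape3)] For every $\theta>0$ there is $t\in\Delta$ with
$\ell(t)\in\mathcal C_L$ and $\|\tau(c(\ell(t)))^{\pm1}-1\|<\theta$.
\end{enumerate}
\end{lem}

\begin{proof}
The group $\widetilde Z_G$ preserves $X^0$. Let $\tau$ be its action on a
finite-dimensional invariant space of regular functions on $X^0$ that contains
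the restrictions of the coordinate functions of $X$. Then 1) follows from
$f(z\cdot o)=(\tau(z)^{-1}f)(o)$.

The map $\f u\to V$ is surjective and $L$-equivariant, so $T_oX^0=V^0$. Suppose a
semisimple element of $Z_L\cup Z_L\w$ acts trivially on $V^0$. Its action on the
jets of any order of regular functions on $X^0$ at $o$ is both unipotent and
semisimple, hence trivial. As $X^0$ is irreducible, the element lies in
$\Ker\tau$. This proves 2).

Since $V$ is even for each simple factor of $L_2$, it is even for $L_2$. By what
we have just seen, every connected component of $Z\w$ meets $\Ker\tau$. Therefore
3) follows from Proposition~\ref{P:component}.
\end{proof}

\subsection{The recursion $w\mapsto wtw^{-1}$}\label{SS:iteration}

\begin{proof}[Proof of Proposition~\ref{P:core}]
For $z\in\widehat Z\w$, let $\delta(z)$ be the larger of the norms of the two maps
\[
\Ad(z),\ \Ad(z^{-1}):\hat{\f n}^+\longrightarrow\hat{\f n}^- .
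\]

\noindent
\textbf{Choice of $t$.}
Fix $s\in\Lambda$ for which $e=e(s)$ is defined, and $R\ge2$ with
$\|\tau(e)^{\pm1}\|\le R$. Take $t\in\Delta$ as in Lemma~\ref{L:tau}~3), with
$\theta=1/(2R^2)$. Choose a compact neighbourhood
$\Omega\subset\widehat{\mathcal C}$ of $\ell(t)$ so small that the following
holds: if the block diagonal part $x'$ of an element of $\Omega$ belongs to $L$,
then
\begin{equation}\label{E:small}
x'\in\mathcal C_L\quad\text{and}\quad\|\tau(c(x'))^{\pm1}-1\|\le\frac1{2R^2}.
\end{equation}
Let $C\ge1$ bound $\|n-1\|$, $\|n'-1\|$ and $\|\Ad(c)^{\pm1}\|$ for all
$ncn'\in\Omega$. Choose $0<\varepsilon<1$ such that
\begin{equation}\label{E:eps}
\|v-1\|\le\varepsilon,\quad\|t'-\ell(t)\|\le\varepsilon
\quad\Longrightarrow\quad vt'v^{-1}\in\Omega .
\end{equation}
Finally choose $\eta>0$ with $C\eta\le1/2$, so small that
\begin{equation}\label{E:eta}
\|u-1\|\le\exp((1+2C)\eta)-1,\quad\|x-1\|\le C\eta
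\end{equation}
imply $\|u-1\|\le\varepsilon$ and $\|xu^{-1}-1\|\le\varepsilon$. In particular
$\eta\le\varepsilon$. None of these choices is affected by rescaling $E$.

\smallskip\noindent
\textbf{Choice of $w_0$.}
We have $\delta(\exp(H^0_k)e)\to0$. Fix $k$ so large that in \eqref{E:turn} the
elements $u_0:=a_k$ and $a_k'$ are within $\eta/2$ of the identity, and
$z_0:=\exp(H_k^0)e$ satisfies $\delta(z_0)\le\eta$. Let $w_0\in\Delta$ be any
element with $\ell(w_0)=g_ksg_k^{-1}$. Then
\[
w_0=u_0z_0v_0,\qquad v_0:=a'_k\,\ell(w_0)^{-1}w_0 .
\]
Now rescale $E$ so that $\|v_0-1\|\le\eta$ and $\|t-\ell(t)\|\le\varepsilon$.

\smallskip\noindent
\textbf{The recursion.}
Put $w_{j+1}=w_jtw_j^{-1}\in\Delta$. We claim that $w_j=u_jz_jv_j$ with
$u_j,v_j\in G$, $z_j\in\widetilde Z_G\cap\widehat Z\w$, and
\begin{equation}\label{E:induct}
\|u_j-1\|\le\varepsilon,\qquad\|v_j-1\|\le\varepsilon,\qquad
\delta(z_j)\le2^{-j}\eta .
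\end{equation}
Suppose these have been constructed up to the index $j$. By \eqref{E:eps},
$v_jtv_j^{-1}\in\Omega\cap G$. By \eqref{E:small} and Lemma~\ref{L:cell}, it
decomposes as $n_jc_jn_j'$ with all three factors in $G$. We set
\[
u_{j+1}=u_j\,(z_jn_jz_j^{-1}),\qquad
z_{j+1}=z_jc_jz_j^{-1},\qquad
v_{j+1}=(z_jn_j'z_j^{-1})\,u_j^{-1}.
\]
Their product is $w_{j+1}$. The two elements in parentheses are within
$C\delta(z_j)\le2^{-j}C\eta$ of the identity. It follows that
\[
\|u_i-1\|\le(1+\eta)\prod_{l\ge0}(1+2^{-l}C\eta)-1\le\exp((1+2C)\eta)-1
\]
for all $i\le j+1$. So \eqref{E:eta} gives the first two inequalities in
\eqref{E:induct} for $j+1$. On $\hat{\f n}^+$, the map $\Ad(z_{j+1})^{\pm1}$ is
the composition
\[
\hat{\f n}^+\xrightarrow{\ \Ad(z_j)^{-1}\ }\hat{\f n}^-
\xrightarrow{\ \Ad(c_j)^{\pm1}\ }\hat{\f n}^+
\xrightarrow{\ \Ad(z_j)\ }\hat{\f n}^- .
\]
Hence $\delta(z_{j+1})\le C\delta(z_j)^2\le\delta(z_j)/2$, and the claim is proved.

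Since $\hat{\f n}^+\ne0$ and $\delta(z_j)\to0$, the elements $z_j$ leave every
compact subset of $G$. The elements $u_j$ and $v_j$ stay in a compact subset. So
the set $\{w_j\}$ is infinite.

\smallskip\noindent
\textbf{Boundedness on $X^0$.}
The elements $c_j$ lie in the compact subset $c(\Omega\cap G)$ of
$\widetilde Z_G$. By \eqref{E:small} and Lemma~\ref{L:cell}, we may rescale $\tau$
so that
\[
\|\tau(c_j)^{\pm1}-1\|\le R^{-2}\qquad\text{for all }j.
\]
This does not change $\tau(z_0)=\tau(e)$. If $\|\tau(z_j)^{\pm1}\|\le R$, then
\[
\|\tau(z_{j+1})^{\pm1}-1\|
\le\|\tau(z_j)\|\,\|\tau(c_j)^{\pm1}-1\|\,\|\tau(z_j)^{-1}\|\le1,
\]
so that $\|\tau(z_{j+1})^{\pm1}\|\le2\le R$. By Lemma~\ref{L:tau}~1), the points
$z_j\cdot o$ stay in a compact set. Consequently there is one compact subset of
$X$ containing all the points
\[
v_j^{-1}\cdot o\qquad\text{and}\qquad w_j\cdot(v_j^{-1}\cdot o)=u_jz_j\cdot o .
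\]
As $\{w_j\}$ is infinite, the action of $\Delta$ is not properly discontinuous.
\end{proof}

\subsection{End of the proof of Theorem~\ref{T:discrete}}\label{SS:end}

We need one classical result.

\begin{fact}[Auslander; see {\cite[Theorem~8.24]{rag}}]\label{F:A}
Let $\Gamma$ be a discrete subgroup of a Lie group, and $P$ a closed connected
solvable normal subgroup. Then the closure of the image of $\Gamma$ in the
quotient by $P$ has a solvable identity component.
\end{fact}

Let $S'$ be the identity component of the closure of $\pi_\odd(\Gamma)$. Its Lie
algebra $\f s'$ is normalized by the Zariski dense group $\Gamma$, so it is an
ideal of $\f s_\odd$. Put
\[
\Gamma':=\Gamma\cap\pi_\odd^{-1}(S').
\]
This is a normal subgroup of $\Gamma$, and $\pi_\odd(\Gamma')$ is dense in $S'$.
The Zariski closure of $\pi(\Gamma')$ is normal in the adjoint group, so it is a
product of simple factors. Its Lie algebra is $\f s'\oplus\f s''$ for an ideal
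$\f s''$ of $\f s_\ev$.

Suppose $\f s''\ne0$. Let $L_1,L_2\subset L$ be the connected subgroups with Lie
algebras $\f s',\f s''$, and let $\Delta$ be the commutator subgroup of
$\Gamma'\cap G^\circ$. The group $\ell(\Gamma'\cap G^\circ)$ lies in the product of
$L_1L_2$ and the centre of $L^\circ$, so $\ell(\Delta)\subset L_1L_2$. In a
connected semisimple group, density and Zariski density are inherited by
subgroups of finite index and by commutator subgroups, and can be checked modulo
a finite centre. Hence $\ell(\Delta)$ satisfies \eqref{E:Lambda}. This
contradicts Proposition~\ref{P:core}.

Therefore $\f s''=0$, and $\pi(\Gamma')$ is a dense subgroup of $S'\times\{1\}$.
Fact~\ref{F:A}, applied to $P=(\Ker\pi)^\circ$, shows that the semisimple group
$S'$ is solvable, hence trivial. Thus $\pi_\odd(\Gamma)$ is discrete,
$\Gamma'=\Gamma\cap\Ker\pi_\odd$, and $\pi(\Gamma')=\{1\}$.
Theorem~\ref{T:discrete} is proved.
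\qed

\section{Proof of Theorem~\ref{T:auslander}}\label{S:auslander}

In view of Corollary~\ref{C:cd}, it remains to compare $d(\f s_\odd)$ with
$\dim V$, and to divide out the solvable part of $\Gamma$.

\subsection{Small representations}

Let $\f r$ be a non-compact simple real Lie algebra. A non-trivial irreducible
real $\f r$-module $W$ is \textit{small} if $\dim_\R W\le d(\f r)$.

\begin{prop}\label{P:small}
Suppose that every non-trivial irreducible constituent of an $\f r$-module $V$ is
small and is not residual. Then $V$ is even.
\end{prop}

\begin{proof}
The non-trivial irreducible modules of a complex simple Lie algebra whose
dimension is less than that of the algebra are known \cite{ave}. Up to duality
they are: the standard modules of the classical algebras; $\Lambda^2$ and $S^2$
for $\f{sl}_m$, and $\Lambda^3$ for $m=6,7,8$; the primitive part of $\Lambda^2$
for $\f{sp}_m$, and that of $\Lambda^3$ for $\f{sp}_3$; some spin and half-spin
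modules; and the modules of dimension $7,26,27,56$ of
$\f g_2,\f f_4,\f e_6,\f e_7$. Comparing dimensions, we find that every small
module occurs, up to duality, in the following table.
\[
\begin{array}{l|c|l}
\f r & d(\f r) & \text{modules}\\ \hline
\f{sl}_m(\R),\ m\ge2 & m(m+1)/2-1 & \R^m,\ \Lambda^2\R^m,\ \Lambda^3\R^6\\
\f{sl}_m(\Hh),\ m\ge3 & 2m^2-m-1 & \Hh^m\\
\f{su}(p,q),\ p+q\ge3,\ (p,q)\ne(2,2) & 2pq & \C^{p+q}\\
\f{sp}_m(\R),\ m\ge3 & m(m+1) & \R^{2m}\\
\f{sp}(p,q),\ p+q\ge3 & 4pq & \Hh^{p+q}\\
\f{so}^*(2m),\ m\ge5 & m(m-1) & \Hh^m\\
\f{so}(p,q),\ p+q\ge5 & pq & \R^{p+q}\ (q\ge2),\ \text{spin}\\
\f g_{2(2)},\ \f f_{4(4)},\ \f e_{6(6)},\ \f e_{7(7)} & 8,\ 28,\ 42,\ 70 &
 \R^7,\ \R^{26},\ \R^{27},\ \R^{56}\\ \hline
\f{sl}_m(\C),\ m\ge2 & m^2-1 & \C^m,\ \Lambda^2\C^m\\
\f{sp}_m(\C),\ m\ge3 & m(2m+1) & \C^{2m}\\
\f{so}_m(\C),\ m=5\text{ or }m\ge7 & m(m-1)/2 & \C^m,\ \text{spin}\\
\f g_2(\C),\ \f f_4(\C),\ \f e_6(\C),\ \f e_7(\C) & 14,\ 52,\ 78,\ 133 &
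 \C^7,\ \C^{26},\ \C^{27},\ \C^{56}
\end{array}
\]
Here $p\ge q\ge1$, and `spin' includes half-spin modules. In the comparison, the
complex dimension has to be doubled when a module has no real form. This removes
$\Lambda^2$ and $S^2$ for $\f{su}(p,q)$, the half-spin modules of $\f{so}^*(10)$,
and the modules of $\f e_{6(2)}$, $\f e_{6(-14)}$, $\f e_{7(-5)}$, for which
$d=40,32,64$. The algebras $\f f_{4(-20)}$, $\f e_{6(-26)}$, $\f e_{7(-25)}$ have
$d=16,26,54$, and so have no small module either. If $\f r$ is complex, a tensor
product of a non-trivial holomorphic and a non-trivial antiholomorphic module has
dimension greater than $\dim_\C\f r=d(\f r)$. In that case only holomorphic
modules, regarded as real ones, can be small.

By \eqref{E:MF}, evenness follows once we find a representative $\w$ acting
trivially on $V^0$, provided that $M$ is connected or that $\f a$ annihilates
$V^0$. For each $\f r$ we use one $\w$ for all constituents. Trivial constituents
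impose no condition. We go through the non-residual entries.

\smallskip
1) No weight vanishes on $\f a_0$ for the following modules: $\R^m$ ($m$ even) and
$\Lambda^3\R^6$ of $\f{sl}_m(\R)$; the standard modules of $\f{sp}_m(\R)$ and
$\f{sp}_m(\C)$; all spin modules; and $\R^{56}$, $\C^{56}$. They do not contribute
to $V^0$.

\smallskip
2) Consider the standard modules of $\f{su}(p,q)$, $\f{sp}(p,q)$, $\f{so}^*(2m)$,
and of $\f{so}(p,q)$ with $q$ even. Here $\f a_0=\f a$. We take $\w$ in the
subgroup $SU(q,q)$, $Sp(q,q)$, $SO^*(4\lfloor m/2\rfloor)$ or $SO(q,q)^\circ$,
whose restricted Weyl group contains $-1$. This subgroup acts trivially on the
zero weight space.

\smallskip
3) For $\f{sl}_m(\C)$ and $\f{sl}_m(\Hh)$, the group $M$ is connected. Let $\w$
send $e_i\mapsto e_{m+1-i}\mapsto-e_i$ for $i\le m/2$, and fix the middle basis
vector if $m$ is odd. In the standard module, only the middle coordinate can be
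annihilated by $\f a_0$. In $\Lambda^2\C^m$, the subspace annihilated by $\f a_0$
is spanned by the vectors $e_i\wedge e_{m+1-i}$. All of these are fixed by $\w$.

\smallskip
4) For $\f{so}_m(\C)$ with $m=4k,\,4k+1,\,4k+2$, the group $M$ is connected, and
$\f a_0$ is a Cartan subspace of $\f{so}_{4k}(\C)$. We take $\w\in SO(4k,\C)$. It
acts trivially on the orthogonal complement of $\C^{4k}$, which is the subspace
annihilated by $\f a_0$.

\smallskip
5) For $\f f_{4(4)}$, $\f f_4(\C)$ and $\f e_6(\C)$, the space $\f a_0$ is a Cartan
subspace of the standard subalgebra $\f{so}(4,4)$ or $\f{so}_8(\C)$. We take $\w$
in the corresponding subgroup. Under it, the modules of dimension $26$ and $27$
are sums of the three $8$-dimensional modules, which have no zero weight, and of
trivial modules. So $\w$ acts trivially on $V^0$. In the first case
$\f a_0=\f a$, and in the other two $M$ is connected.

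\smallskip
The same $\w$ serves for the dual modules. The remaining entries of the table are
those of \eqref{E:list}.
\end{proof}

\subsection{A dimension inequality}

\begin{lem}\label{L:sum}
Let $\f r_1,\dots,\f r_m$ be non-compact simple Lie algebras and $V$ a real module
of their direct sum. For each $i$, let $W_i\subset V$ be a non-trivial irreducible
$\f r_i$-submodule. Then $\sum_i\dim W_i\le\dim V$.
\end{lem}

\begin{proof}
We use induction on $m$, the case $m=1$ being clear. Assign each $W_i$ to an
irreducible summand of $V$ in which it occurs. In this way we reduce to the case
where $V$ is irreducible. Then $V\simeq W_1\otimes_{\mathbb D}V'$, where
$\mathbb D\in\{\R,\C,\Hh\}$ is the commutant of $W_1$, and $\f r_2,\dots,\f r_m$
act $\mathbb D$-linearly on $V'$. The modules $W_2,\dots,W_m$ occur in $V'$. A
non-compact simple Lie algebra acts trivially on a space of dimension one over
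$\mathbb D$. So $W_1$ and $V'$ both have dimension at least two over $\mathbb D$,
and
\[
\dim V\ge2\max(\dim W_1,\dim V')\ge\dim W_1+\dim V'.
\]
The induction hypothesis applies to $V'$.
\end{proof}

\begin{prop}\label{P:ineq}
If $V\ne0$ contains no residual module of a simple ideal of $\f s$, then
$d(\f s_\odd)<\dim V$.
\end{prop}

\begin{proof}
Let $\f r_1,\dots,\f r_m$ be the non-compact simple ideals of $\f s_\odd$. If
$m=0$, then $d(\f s_\odd)=0$. Otherwise Proposition~\ref{P:small} provides, for
each $i$, an irreducible $\f r_i$-submodule $W_i$ of $V$ with
$\dim W_i>d(\f r_i)$. We sum over $i$ and apply Lemma~\ref{L:sum}.
\end{proof}

\subsection{End of the proof of Theorem~\ref{T:auslander}}

We argue by induction on $n=\dim X$. If $n=0$, then $\Gamma$ is finite. Let $n>0$.
The kernel of the action of $G$ on $X$ meets $\Gamma$ in a finite group. Passing to
the algebraic quotient, we may thus assume that the action is faithful.

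We claim that $\Gamma\cap U\ne\{1\}$. Suppose the contrary, and let
$\gamma\in\Gamma\cap\Ker\pi$. Then $\ell(\gamma)$ is central in $L$, so
$[\gamma,\Gamma]\subset\Gamma\cap U=\{1\}$, and $\gamma$ is central in $G$. Its
semisimple part is central too, and therefore lies in $L$. A central element
fixing $o$ acts trivially on $X$, so $\gamma$ is unipotent. Then $\ell(\gamma)$ is
a central unipotent element of a reductive group, whence $\gamma\in U$ and
$\gamma=1$. Thus $\Gamma\cap\Ker\pi$ is trivial.

The group $\Gamma$ acts properly discontinuously and cocompactly on a contractible
$n$-manifold. It is therefore finitely generated, and by Selberg's lemma it has a
torsion-free subgroup of finite index. This subgroup is Zariski dense and has
cohomological dimension $n$. Corollary~\ref{C:cd} and Proposition~\ref{P:ineq}
give
\[
n\le d(\f s_\odd)<n,
\]
which is absurd. The claim follows.

Let $N$ be the Zariski closure of $\Gamma\cap U$. It is a non-trivial connected
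unipotent normal subgroup of $G$, and $\Gamma\cap N$ is a cocompact lattice in $N$
\cite[Ch.~II]{rag}. Put
\[
G':=G/N,\qquad X':=N\backslash X=G/HN,\qquad\Gamma':=\Gamma/(\Gamma\cap N).
\]
Since $N$ is normal and acts non-trivially, $\dim X'<n$.

The action of $\Gamma'$ on $X'$ is cocompact. It is also properly discontinuous.
Indeed, write $N=(\Gamma\cap N)C_N$ with $C_N$ compact, and let $C'\subset X'$ be
the image of a compact set $C\subset X$. If $\gamma C'$ meets $C'$, then some
element of the coset $(\Gamma\cap N)\gamma$ moves $C$ to a set meeting $C_NC$.
There are only finitely many such elements of $\Gamma$.

The tangent module of $X'$ is a quotient of $V$, so it contains no residual
module. By induction, $\Gamma'$ is virtually polycyclic. As $\Gamma\cap N$ is
finitely generated and nilpotent, $\Gamma$ is virtually polycyclic as well.
Theorem~\ref{T:auslander} is proved.
\qed

\begin{thebibliography}{99}

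\bibitem{ams02}
{\sc H. Abels, G. A. Margulis and G. A. Soifer},
{\it On the Zariski closure of the linear part of a properly discontinuous group of affine transformations},
J. Differential Geom. {\bf 60} (2002), 315--344.

\bibitem{ams05}
{\sc H. Abels, G. A. Margulis and G. A. Soifer},
{\it The Auslander conjecture for groups leaving a form of signature $(n-2,2)$ invariant},
Israel J. Math. {\bf 148} (2005), 11--21.

\bibitem{ams11}
{\sc H. Abels, G. A. Margulis and G. A. Soifer},
{\it The linear part of an affine group acting properly discontinuously and leaving a quadratic form invariant},
Geom. Dedicata {\bf 153} (2011), 1--46.

\bibitem{ams6}
{\sc H. Abels, G. A. Margulis and G. A. Soifer},
{\it The Auslander conjecture for dimension less than $7$},
arXiv:1211.2525.

\bibitem{ave}
{\sc E. M. Andreev, \`E. B. Vinberg and A. G. \`Elashvili},
{\it Orbits of greatest dimension in semi-simple linear Lie groups},
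Funct. Anal. Appl. {\bf 1} (1967), 257--261.

\bibitem{auslander}
{\sc L. Auslander},
{\it The structure of complete locally affine manifolds},
Topology {\bf 3} (1964), suppl.~1, 131--139.

\bibitem{benoist}
{\sc Y. Benoist},
{\it Actions propres sur les espaces homog\`enes r\'eductifs},
Ann. of Math. {\bf 144} (1996), 315--347.

\bibitem{dgk}
{\sc J. Danciger, F. Gu\'eritaud and F. Kassel},
{\it Proper affine actions for right-angled Coxeter groups},
Duke Math. J. {\bf 169} (2020), 2231--2280.

\bibitem{fg}
{\sc D. Fried and W. M. Goldman},
{\it Three-dimensional affine crystallographic groups},
Adv. Math. {\bf 47} (1983), 1--49.

\bibitem{gk}
{\sc W. M. Goldman and Y. Kamishima},
{\it The fundamental group of a compact flat Lorentz space form is virtually polycyclic},
J. Differential Geom. {\bf 19} (1984), 233--240.

\bibitem{gom}
{\sc I. Ya. Gol'dsheid and G. A. Margulis},
{\it Lyapunov indices of a product of random matrices},
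Russian Math. Surveys {\bf 44} (1989), no.~5, 11--71.

\bibitem{grm}
{\sc F. Grunewald and G. A. Margulis},
{\it Transitive and quasitransitive actions of affine groups preserving a generalized Lorentz-structure},
J. Geom. Phys. {\bf 5} (1988), 493--531.

\bibitem{gur}
{\sc Y. Guivarc'h and A. Raugi},
{\it Actions of large semigroups and random walks on isometric extensions of boundaries},
Ann. Sci. \'Ecole Norm. Sup. {\bf 40} (2007), 209--249.

\bibitem{jorgensen}
{\sc T. J{\o}rgensen},
{\it On discrete groups of M\"obius transformations},
Amer. J. Math. {\bf 98} (1976), 739--749.

\bibitem{knapp}
{\sc A. W. Knapp},
{\it Lie Groups Beyond an Introduction}, 2nd ed., Birkh\"auser, 2002.

\bibitem{kobayashi96}
{\sc T. Kobayashi},
{\it Criterion for proper actions on homogeneous spaces of reductive groups},
J. Lie Theory {\bf 6} (1996), 147--163.

\bibitem{kn}
{\sc T. Kobayashi and S. Nasrin},
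{\it Deformation of properly discontinuous actions of $\mathbb Z^k$ on $\R^{k+1}$},
Internat. J. Math. {\bf 17} (2006), 1175--1193; arXiv:math/0603318.

\bibitem{margulis}
{\sc G. A. Margulis},
{\it Free completely discontinuous groups of affine transformations},
Dokl. Akad. Nauk SSSR {\bf 272} (1983), 785--788.

\bibitem{milnor}
{\sc J. Milnor},
{\it On fundamental groups of complete affinely flat manifolds},
Adv. Math. {\bf 25} (1977), 178--187.

\bibitem{rag}
{\sc M. S. Raghunathan},
{\it Discrete Subgroups of Lie Groups}, Springer, 1972.

\bibitem{shimizu}
{\sc H. Shimizu},
{\it On discontinuous groups operating on the product of the upper half planes},
Ann. of Math. {\bf 77} (1963), 33--71.

\bibitem{smilga20}
{\sc I. Smilga},
{\it Construction of Milnorian representations},
Geom. Dedicata {\bf 206} (2020), 55--73.

\bibitem{smilga22}
{\sc I. Smilga},
{\it Proper affine actions: a sufficient criterion},
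Math. Ann. {\bf 382} (2022), 513--605.

\bibitem{soifer}
{\sc G. A. Soifer},
{\it Affine crystallographic groups},
Amer. Math. Soc. Transl. Ser.~2 {\bf 163} (1995), 165--170.

\bibitem{tomanov90}
{\sc G. Tomanov},
{\it The virtual solvability of the fundamental group of a generalized Lorentz space form},
J. Differential Geom. {\bf 32} (1990), 539--547.

\bibitem{tomanov16}
{\sc G. Tomanov},
{\it Properly discontinuous group actions on affine homogeneous spaces},
Proc. Steklov Inst. Math. {\bf 292} (2016), 260--271.

\end{thebibliography}
\end{document}
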